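\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\newtheorem{question}{Question}

\title{Schr\"odinger equations, local operators and sets of positive measure}
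\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the zero sets of local solutions of time-dependent Schr\"odinger equations, up to sets of measure zero. The leading coefficients are Lipschitz in space, the lower order ones are bounded in space, and all of them may depend on time with Gevrey regularity of order $2$. No boundary or growth condition is imposed. We prove that at almost every time, and on each component of its domain, a solution either vanishes identically or is non-zero almost everywhere. This appears to be new even for the free equation in one space dimension. The proof rests on a result in one variable: if the Fourier transform of $f$ decays like $\exp(-\delta\sqrt{\tau})$ on the positive half-line, then the infinite order differential operators $\cosh(y\sqrt{D})$, $|y|\leq\delta$, preserve the vanishing of $f$ on every measurable set. As applications, we show that molecular wave functions in time-dependent fields are non-zero almost everywhere, and that Schr\"odinger equations with potentials of Gevrey order $2$ in time are approximately controllable from every space-time set of positive measure.
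\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
Our subject is the Schr\"odinger equation
\begin{equation}\label{Eq}
 i\partial_t u+Lu=0,\qquad Lu:=\dv(a\nabla u)+b\cdot\nabla u+cu,
\end{equation}
in an open set $\cO\subset\R\times\R^d$, $d\geq1$. Here $a(t,x)$ is a real positive definite matrix, $b(t,x)$ and $c(t,x)$ are complex-valued, and $\dv$ and $\nabla$ act in $x$. The solutions are \emph{local}, meaning that nothing is assumed about them near $\partial\cO$ or at infinity. We want to know on which sets of positive Lebesgue measure they can vanish.

For elliptic and parabolic equations this problem is understood. A solution which vanishes on a set of positive measure vanishes to infinite order at suitable density points of the set, and a strong unique continuation theorem finishes the argument. See de Figueiredo and Gossez \cite{FG}, and Burq and Zuily \cite{BZuily}. The first step depends on a Caccioppoli inequality. No such inequality holds for \eqref{Eq}, which does not smooth its local solutions.

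The known results for \eqref{Eq} fall into two groups. The first concerns \emph{open} zero sets. By Holmgren's theorem, the work of Masuda \cite{Masuda}, and the theory of Tataru \cite{Tataru}, Robbiano and Zuily \cite{RZ} and H\"ormander \cite{Hormander}, vanishing on an open set spreads along the hyperplanes $t=\text{const}$ when the coefficients are analytic in time and regular enough in space. Filippas, Laurent and L\'eautaud \cite{FLL} proved the same for a time-independent Lipschitz matrix $a$ and bounded $b,c$ which are only of Gevrey order $2$ in time. Mere smoothness is not enough if $d\geq2$, by examples of Lascar and Zuily \cite{LZ}.

The second group concerns measurable zero sets of \emph{global} solutions $e^{-itH}u_0$, with $H$ independent of time and bounded from below. Such a solution extends analytically to a half-plane in $t$, so the Luzin--Privalov theorem reduces the problem to a zero set of the form $\R\times S$. This is how Burq and Zhu \cite{BZ1,BZ2} obtain the uniqueness theorems needed in their work on observability from measurable sets. Local solutions in one space dimension which vanish on a product $I\times S$, with $I$ an interval and the potential independent of time, are treated by Chen, Liu and Liu \cite{CLL}.

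The analytic extension is lost if $H$ depends on time, if $H$ is not semibounded, or if the solution is only local. As far as we know, it has been an open problem whether a local solution of $i\partial_tu+\partial_x^2u=0$ can vanish on a set of positive measure without vanishing on time slices. We solve this problem in all dimensions, for a class of equations which contains the one in \cite{FLL}.

\subsection{Zero sets of local solutions}
By a \emph{cylinder} we mean a product $I\times B$ of a bounded open interval and an open ball.

\begin{defn}\textbf{(Admissible operators)}\label{AdmDef}
The operator $L$ in \eqref{Eq} is \emph{admissible} in $\cO$ if each point of $\cO$ lies in a cylinder $I\times B\subset\cO$ on which the following holds, for some constants $M,R\geq1$.
\begin{enumerate}[(i)]
\item The matrix $a$ is real and symmetric, and $a\geq M^{-1}\Id$.
\item The map $t\mapsto(a,b,c)(t,\cdot)$ is smooth from $I$ to $W^{1,\infty}(B)\times L^\infty(B)\times L^\infty(B)$, and
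\[
 \|\partial_t^ja(t)\|_{W^{1,\infty}}+\|\partial_t^jb(t)\|_{L^\infty}+\|\partial_t^jc(t)\|_{L^\infty}\leq MR^j(j!)^2,\qquad t\in I,\ j\geq0.
\]
\end{enumerate}
\end{defn}

The class in (ii) is not quasianalytic, so the coefficients may be switched on and off in time.

\begin{defn}\textbf{(Local solutions)}\label{SolDef}
A function $u\in L^2_{\loc}(\cO)$ is a \emph{local solution} if it satisfies \eqref{Eq} in the sense of distributions, and each point of $\cO$ lies in a cylinder $I\times B\subset\cO$ such that $\chi u\in H^{-1}(\R;H^1(B))$ for all $\chi\in C_c^\infty(I)$.
\end{defn}

The last requirement gives a meaning to $a\nabla u$ and $b\cdot\nabla u$. It holds whenever $\nabla u\in L^2_{\loc}(\cO)$, and we shall see that it also holds for the usual evolutions with $L^2$ data. We write $\cO_t=\{x:(t,x)\in\cO\}$.

\begin{mainthm}\label{ThmA}
Let $L$ be admissible in $\cO$ and let $u$ be a local solution of \eqref{Eq}. For almost every $t\in\R$ and every connected component $\Omega$ of $\cO_t$, the following statements are equivalent.
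\begin{enumerate}[(i)]
\item The function $u(t,\cdot)$ vanishes on a subset of $\Omega$ of positive measure.
\item The function $u(t,\cdot)$ vanishes almost everywhere in $\Omega$.
\end{enumerate}
\end{mainthm}

The exceptional set of times is necessary, as one sees from a free wave with compactly supported initial data. Applied to open zero sets, Theorem \ref{ThmA} gives \cite[Theorem 1.2]{FLL}, now with a time-dependent principal part. Since the theorem is local, it also holds on manifolds.

Suppose that $\cO=I\times\Omega$ and $u\in L^2_{\loc}(I;H^1_{\loc}(\Omega))$. The equation shows that $t\mapsto u(t,\cdot)$ is continuous with values in the distributions on $\Omega$. Hence the times at which $u(t,\cdot)\neq0$ form an open set, and we obtain the following description.

\begin{cor}\label{CylCor}
Let $\Omega\subset\R^d$ be open and connected, let $L$ be admissible in $I\times\Omega$, and let $u\in L^2_{\loc}(I;H^1_{\loc}(\Omega))$ solve \eqref{Eq}. There is an open set $J\subset I$ such that $\{u\neq0\}$ differs from $J\times\Omega$ by a set of measure zero.
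\end{cor}

\begin{example}
Every open set $J$ occurs for the free equation. Take a function $g$ of Gevrey order $3/2$ which is positive on $J$ and vanishes with all its derivatives off $J$, and put
\[
 u(t,x)=\sum_{k\geq0}(-i)^kg^{(k)}(t)\frac{x_1^{2k}}{(2k)!}.
\]
This is a solution of $i\partial_tu+\Delta u=0$, and $u(t,\cdot)\neq0$ exactly when $t\in J$.
\end{example}

\subsection{Local operators and one-sided spectral decay}
Put $D=-i\partial_t$ and $\tau_\pm=\max(\pm\tau,0)$. The operator $D-L$ is elliptic at positive time frequencies. We will show that local solutions therefore belong, as functions of $t$ and after a cutoff, to the following class.

\begin{defn}\textbf{(One-sided spectral decay)}
For $\delta>0$, the class $\cR_\delta$ consists of those $f\in L^2(\R)$ for which
\[
 \|f\|_\delta^2:=\frac1{2\pi}\int_\R e^{2\delta\sqrt{\tau_+}}|\widehat f(\tau)|^2\,d\tau<\infty.
\]
\end{defn}

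A function in $\cR_\delta$ need not be continuous, and it may have compact support. Its zero set nevertheless has some structure. Malman \cite{Malman} proved that one-sided decay of this order forces $\{f\neq0\}$ to be an open set, up to measure zero, on which $\log|f|$ is locally integrable. We need a different property of the zero set, which will replace the Luzin--Privalov theorem. The function $\tau\mapsto\cosh(y\sqrt\tau)$ is entire, and on $\R$ it is bounded by $e^{|y|\sqrt{\tau_+}}$. So $\cosh(y\sqrt D)$ maps $\cR_\delta$ into $L^2(\R)$ when $-\delta\leq y\leq\delta$.

\begin{mainthm}\label{ThmB}
If $f\in\cR_\delta$ and $-\delta\leq y\leq\delta$, then $\cosh(y\sqrt D)f$ vanishes almost everywhere on the set $\{f=0\}$.
\end{mainthm}

Multipliers with entire symbols of minimal exponential type preserve vanishing on intervals. They are the local operators studied by de Branges \cite{deBranges}. For measurable sets the matter is more delicate, and Kargaev \cite{Kargaev} constructed such a multiplier which does not preserve vanishing on sets of positive measure.

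\subsection{Wave functions and controllability}
Theorem \ref{ThmA} gives new information also on global solutions.

\begin{example}
Consider $N$ electrons in an external electromagnetic field, together with finitely many nuclei moving along trajectories $r_k(t)\in\R^3$:
\[
 H(t)=\sum_{j=1}^N\Big(\big(-i\nabla_j-\mathsf A(t,x_j)\big)^2+V(t,x_j)-\sum_k\frac{Z_k}{|x_j-r_k(t)|}\Big)+\sum_{j<l}\frac1{|x_j-x_l|}.
\]
Assume that $r_k$, $\mathsf A$ and $V$ are of Gevrey order $2$ in $t\in I$, the last two with values in $W^{1,\infty}_{\loc}$ and $L^\infty_{\loc}$. No growth condition is needed, so a laser pulse $V(t,x)=\mathsf E(t)\cdot x$ is allowed. The operator $-H(t)$ is admissible off the collision set. At each time this set is a finite union of affine subspaces of codimension $3$, so its complement is connected and has full measure. Let $\psi\in L^2_{\loc}(I;H^1_{\loc}(\R^{3N}))$ solve $i\partial_t\psi=H(t)\psi$, with $\|\psi(t)\|_{L^2}=1$. By Theorem \ref{ThmA}, $\psi\neq0$ almost everywhere in $I\times\R^{3N}$.
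\end{example}

In the next result $H$ need not be semibounded, and its boundary conditions are arbitrary.

\begin{mainthm}\label{ThmC}
Let $\Omega\subset\R^d$ be open and connected. Let $H$ be a self-adjoint operator in $L^2(\Omega)$, with domain contained in $H^1_{\loc}(\Omega)$, which acts as $-L$ for a time-independent admissible $L$. Let $V\in L^\infty((0,t_1)\times\Omega)$ be such that $L-V$ is admissible, and let $E\subset(0,t_1)\times\Omega$ have positive measure. Then, for each initial state in $L^2(\Omega)$, the final states $\psi(t_1)$ of
\[
 i\partial_t\psi=H\psi+V\psi+1_Eg,\qquad g\in L^2((0,t_1)\times\Omega),
\]
are dense in $L^2(\Omega)$.
\end{mainthm}

For the Dirichlet realization and sets $E=(0,t_1)\times\omega$ with $\omega$ open, this kind of approximate controllability is proved in \cite{FLL}.

\subsection{Comments and questions}
\subsubsection{The method}
Suppose that $L$ does not depend on time. At a fixed time, the function $\cosh(y\sqrt D)u$ then solves a wave equation in the variables $(y,x)$. By Theorem \ref{ThmB} it vanishes on the product of an interval with the zero set of $u(t,\cdot)$. An arbitrary zero set has thus been exchanged for a product set. When $L$ depends on time, the wave equation acquires memory terms, which we handle by passing to an infinite elliptic system.

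Several of the tools are borrowed. The use of harmonic measure in thin strips in Section \ref{StripSec} goes back to Beurling's work on quasianalyticity \cite{Beurling}. The density point argument in Lemma \ref{OrderLem} follows \cite{FG}. Adding a variable, at the cost of an error which vanishes to high order, is a device from the strong unique continuation theory of the wave equation; see Lebeau \cite{Lebeau} and Vessella \cite{Vessella}. Apart from textbook facts, the only result which we use without proof is an elliptic Carleman estimate, stated in Section \ref{CarlSec}.

\subsubsection{Two questions}
Our argument gives no bound on the measure of the set where $u$ is small.

\begin{question}
In Corollary \ref{CylCor}, is $\log|u|$ locally integrable in $J\times\Omega$, where $J=\{t:u(t,\cdot)\neq0\}$?
\end{question}

In one space dimension, unique continuation from open sets requires no time regularity of the lower order terms (see the discussion in \cite{FLL}).

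\begin{question}
Does Theorem \ref{ThmA} hold for $i\partial_t+\partial_x^2+c(t,x)$ with $d=1$ and $c$ only bounded?
\end{question}

\subsection{Plan of the article}
Theorem \ref{ThmB} is proved in Section \ref{StripSec}, and the one-sided spectral decay of solutions in Section \ref{DecaySec}. In Section \ref{BesselSec} we combine the two and derive an infinite elliptic system at almost every time. Section \ref{SystemSec} contains a unique continuation theorem for this system. Theorems \ref{ThmA} and \ref{ThmC} follow in Section \ref{FinalSec}.

\subsection{Notation}
Fourier transforms are taken in $t$ only, with $\widehat f(\tau)=\int f(t)e^{-i\tau t}dt$, and $m(D)$ is the multiplier with symbol $m(\tau)$. Balls of radius $r$ centred at the origin are denoted by $B_r$ in $\R^d$ and by $\bB_r$ in $\R^{d+1}$. For functions, $\|\cdot\|$ is the $L^2$-norm, and $\|\cdot\|_S$ is the $L^2$-norm over a set $S$. The Lebesgue measure of $S$ is $|S|$.

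\section{Thin strips and local operators}\label{StripSec}

In this section we fix $f\in\cR_\delta$ with $\|f\|_\delta=1$, and we put
\[
 F=\{f=0\},\qquad A=\delta^2/4,\qquad \tau_s=A/s^2\quad(s>0).
\]
We will show that Gaussian averages in $y$ of $\cosh(y\sqrt D)f$ are exponentially small on $F$.

\subsection{Two estimates}
Let $p_s(y)=(4\pi s)^{-1/2}e^{-y^2/4s}$. The integral of $p_s(y)\cosh(y\sqrt\tau)$ over $y\in\R$ equals $e^{s\tau}$. We compare this with
\[
 k_s(\tau):=\int_{-\delta}^{\delta}p_s(y)\cosh(y\sqrt\tau)\,dy.
\]

\begin{lem}\label{GaussLem}
For $s>0$ and $\tau\in\R$ we have
\[
 \big|k_s(\tau)-1_{\{\tau\leq\tau_s\}}e^{s\tau}\big|\leq e^{-A/s}e^{\delta\sqrt{\tau_+}}.
\]
\end{lem}

\begin{proof}
Put $\xi=\sqrt{\tau_+}$. Expanding the square gives
\[
 p_s(\delta+r)e^{\xi(\delta+r)}=e^{\xi\delta-A/s}\,p_s(r)\,e^{(\xi-\delta/(2s))r}.
\]
If $\tau\leq\tau_s$, the last factor is at most $1$ for $r>0$, and the quantity to be estimated is at most $2\int_\delta^\infty p_s(y)e^{\xi y}dy$. If $\tau>\tau_s$, the last factor is at most $1$ for $r<0$, and $0\leq k_s(\tau)\leq\int_{-\infty}^\delta p_s(y)e^{\xi y}dy$. Since $p_s$ has mass $1/2$ on each half-line, the claim follows in both cases.
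\end{proof}

The truncated symbol in the lemma corresponds to the analytic function
\[
 f_s(z):=\frac1{2\pi}\int_{-\infty}^{\tau_s}\widehat f(\tau)e^{i\tau z}\,d\tau,\qquad\Im z<0.
\]
By Plancherel's theorem and Lemma \ref{GaussLem},
\begin{equation}\label{GaussErr}
 \|k_s(D)f-f_s(\cdot-is)\|\leq e^{-A/s}.
\end{equation}

\begin{lem}\label{StripLem}
If $t$ is a density point of $F$, then $\limsup_{s\to0^+}s\log|f_s(t-is)|\leq-A$.
\end{lem}

\begin{proof}
For $0\leq r\leq2s$ and $\tau\leq\tau_s$ we have $r\tau\leq\delta\sqrt{\tau_+}$, and so $\|f_s(\cdot-ir)\|\leq1$. Thus $f_s$ belongs to the Hardy space $H^2$ of the strip $-2s<\Im z<0$. Its boundary function on $\R$ satisfies
\[
 \|f_s\|_F\leq\|f-f_s\|\leq e^{-\delta\sqrt{\tau_s}}=e^{-2A/s}.
\]
Define $g$ on the boundary of the strip by $g=e^{2A/s}|f_s|$ on $F$ and $g=|f_s|$ elsewhere. The integral of $g^2$ over the two boundary lines is at most $3$.

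The harmonic measure $\omega_s$ of the strip at the point $t-is$ has, on each of these lines, the density
\[
 t'\mapsto\frac{1}{4s\cosh\big(\pi(t'-t)/(2s)\big)}.
\]
Each line has mass $1/2$. Since $t$ is a density point, $\omega_s(F)\to1/2$ as $s\to0^+$. The logarithm of the modulus of an $H^2$-function is dominated by the Poisson integral of its boundary values. Together with Jensen's inequality, this gives
\[
 \log|f_s(t-is)|\leq\int\log g\,d\omega_s-\frac{2A}s\,\omega_s(F)\leq\frac12\log\frac3{4s}-\frac{2A}s\,\omega_s(F).
\]
Multiply by $s$ and let $s\to0^+$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmB}}
The map $y\mapsto\cosh(y\sqrt D)f$ is even and continuous from $[-\delta,\delta]$ to $L^2(\R)$. Represent it by a function $h\in L^2(\R\times(-\delta,\delta))$. For each $s$ and almost every $t$,
\[
 k_s(D)f(t)=2\int_0^\delta p_s(y)h(t,y)\,dy.
\]
By \eqref{GaussErr}, the series
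\[
 \sum_{n\geq1}n^{-2}e^{2An}\big|k_{1/n}(D)f(t)-f_{1/n}(t-i/n)\big|^2
\]
is integrable in $t$, so its terms are bounded for almost every $t$. Lemma \ref{StripLem} now shows that, for almost every $t\in F$,
\begin{equation}\label{Moments}
 \limsup_{n\to\infty}\Big|\int_0^\delta e^{-ny^2/4}h(t,y)\,dy\Big|^{1/n}\leq e^{-A}.
\end{equation}
Fix such a $t$, with $h(t,\cdot)\in L^2(0,\delta)$. The integrals in \eqref{Moments} are the moments of the image of the measure $h(t,y)\,dy$ under $y\mapsto e^{-y^2/4}$. This image is an absolutely continuous measure on $[e^{-A},1]$. By \eqref{Moments}, the Laurent series of its Cauchy transform converges for $|z|>e^{-A}$. So the Cauchy transform has no jump across $(e^{-A},1]$, and the measure is zero.

Hence $h=0$ almost everywhere on $F\times(-\delta,\delta)$. This proves the theorem for almost every $y$, and by continuity for every $y\in[-\delta,\delta]$. \qed

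\section{One-sided spectral decay of solutions}\label{DecaySec}

\subsection{Localization and Gevrey multipliers}
Let $L$ and $u$ be as in Theorem \ref{ThmA}. Fix a point $(t_*,x_*)\in\cO$ and a cylinder $I\times B$ around it as in Definitions \ref{AdmDef} and \ref{SolDef}, with $u\in L^2(I\times B)$.

A \emph{Gevrey multiplier} is a smooth, compactly supported map $g:\R\to L^\infty(B)$, with scalar, vector or matrix values, such that $\|g^{(j)}(t)\|_{L^\infty}\leq C^{j+1}(j!)^2$ for some $C$ and all $j,t$. Products and $t$-derivatives of Gevrey multipliers are Gevrey multipliers, and the class contains cutoff functions of $t$. Integrating by parts $j$ times and optimizing in $j$, we find $\kappa>0$ such that
\begin{equation}\label{GevDecay}
 \|\widehat g(\sigma)\|_{L^\infty}\leq Ce^{-\kappa\sqrt{|\sigma|}},\qquad\sigma\in\R.
\end{equation}

Take a Gevrey cutoff $0\leq\zeta(t)\leq1$, supported in $I$ and equal to $1$ near $t_*$. Replace $a,b,c$ by $\Id+\zeta(a-\Id)$, $\zeta b$, $\zeta c$, and replace $I$ by an interval around $t_*$ on which $\zeta=1$. After enlarging $M$ and $R$, we may thus assume that the bounds of Definition \ref{AdmDef} hold on $\R\times B$, and that $a-\Id$, $b$ and $c$ are Gevrey multipliers. The equation reads $(D-L)u=0$ in $I\times B$.

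\begin{lem}\label{MultLem}
Let $g$ be a Gevrey multiplier satisfying \eqref{GevDecay}, and let $0<\eta\leq\kappa/2$. Let $m$ be a bounded positive function such that $m(\tau)\leq m(\tau')e^{\eta\sqrt{|\tau-\tau'|}}$ for all $\tau,\tau'$. If $f\in H^{-1}(\R;L^2(B))$ and $m(D)f\in L^2(\R\times B)$, then
\[
 \|m(D)(gf)-g\,m(D)f\|\leq C\eta\|m(D)f\|,\qquad\|m(D)(gf)\|\leq C\|m(D)f\|,
\]
where $C$ depends only on $g$ and $\kappa$.
\end{lem}

\begin{proof}
The Fourier transform of the commutator is
\[
 \frac1{2\pi}\int_\R\widehat g(\sigma)\Big(\frac{m(\tau)}{m(\tau-\sigma)}-1\Big)(m\widehat f)(\tau-\sigma)\,d\sigma.
\]
The middle factor has modulus at most $\eta\sqrt{|\sigma|}\,e^{\eta\sqrt{|\sigma|}}$. Minkowski's inequality and \eqref{GevDecay} give the first estimate, and the second follows from it.
\end{proof}

\subsection{The decay estimate}

\begin{prop}\label{DecayProp}
There exist a cylinder $I'\times B'\subset I\times B$ around $(t_*,x_*)$, a function $\chi\in C_c^\infty(I)$ equal to $1$ on $I'$, and $\delta>0$, such that both $f=\chi u$ and $f=\chi'u$ satisfy
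\begin{equation}\label{Decay}
 \int_\R e^{2\delta\sqrt{\tau_+}}\Big(\|\widehat f(\tau)\|_{B'}^2+\frac{\|\nabla\widehat f(\tau)\|_{B'}^2}{(1+|\tau|)^2}\Big)d\tau<\infty.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\|u\|_{I\times B}\leq1$. Let $\theta(t,x)=\theta_1(t)\theta_2(x)$, where $\theta_1$ is a Gevrey cutoff supported in $I$ and equal to $1$ near $t_*$, and $\theta_2\in C_c^\infty(B)$ equals $1$ on a ball $B'$ around $x_*$. Both take values in $[0,1]$. Let $\chi$ be a Gevrey cutoff which is supported in $\{\theta_1=1\}$ and equals $1$ on an interval $I'$ around $t_*$.

Put $u_n=\theta^nu$. For $n\geq3$, the product rule gives
\begin{equation}\label{unEq}
\begin{aligned}
 (D-L)u_n={}&n(D\theta-b\cdot\nabla\theta)u_{n-1}-n\dv(u_{n-1}a\nabla\theta)\\
 &-n\,a\nabla\theta\cdot\nabla u_{n-1}+n(n-1)(a\nabla\theta\cdot\nabla\theta)u_{n-2}
\end{aligned}
\end{equation}
in $\R\times B$. Choose $\kappa$ so that \eqref{GevDecay} holds for $a-\Id$, $b$, $c$, $\chi$, $\chi'$ and the Gevrey multipliers on the right of \eqref{unEq}. For $0<\varepsilon\leq\min(1,\kappa/4)$ define
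\[
 m_n(\tau)=\frac{\exp\big(\min(n,\varepsilon\sqrt{\tau_+})\big)}{1+\varepsilon^2|\tau|},\qquad U_n=m_n(D)u_n,\qquad n\geq1.
\]
Since $1+r^2\leq e^r$ for $r\geq0$, Lemma \ref{MultLem} applies to $m_n$ with $\eta=2\varepsilon$. Also $m_{n+1}\leq e\,m_n$. By Definition \ref{SolDef}, $U_n$ belongs to $L^2(\R;H^1_0(B))\cap H^1(\R;L^2(B))$, so
\[
 \cE_n:=\big(\|\nabla U_n\|^2+\|D_+^{1/2}U_n\|^2\big)^{1/2}
\]
is finite. We split the frequencies according to whether $\varepsilon\sqrt{\tau_+}\geq n/2$ or not. As $\|u_n\|\leq1$, this gives the first of the inequalities
\begin{equation}\label{Split}
 n\|U_n\|\leq2\varepsilon\cE_n+ne^{n/2},\qquad\|D_-^{1/2}U_n\|\leq\varepsilon^{-1}.
\end{equation}
The second holds because $m_n(\tau)=(1+\varepsilon^2|\tau|)^{-1}$ for $\tau<0$.

For $n\geq3$, let $\cE_n^*$ and $N_n$ be the maxima of $\cE_j$ and of $n\|U_j\|$ over $n-2\leq j\leq n$. Apply $m_n(D)$ to \eqref{unEq}, pair with $U_n$ and take real parts. If $\varepsilon$ is small, the first estimate in Lemma \ref{MultLem} shows that the second order term on the left contributes at least $(2M)^{-1}\|\nabla U_n\|^2$. The second estimate bounds the terms containing $b$ or $c$, and all terms on the right. We obtain
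\[
 \frac1{2M}\|\nabla U_n\|^2+\|D_+^{1/2}U_n\|^2-\|D_-^{1/2}U_n\|^2\leq CN_n(N_n+\cE_n^*),
\]
with $C$ independent of $n$ and $\varepsilon$. By \eqref{Split}, $N_n\leq6\varepsilon\cE_n^*+3ne^{n/2}$. Therefore
\[
 \cE_n^2\leq C\varepsilon(\cE_n^*)^2+C_\varepsilon n^2e^n.
\]
We now fix $\varepsilon$ with $C\varepsilon\leq1/4$, and allow constants to depend on it. Then $\cE_n\leq\frac12\cE_n^*+Cne^{n/2}$, and induction gives $\cE_n\leq C'ne^{n/2}$ for all $n$.

On $\R\times B'$ we have $\chi u=\chi u_n$ and $\chi'u=\chi'u_n$. So Lemma \ref{MultLem} and \eqref{Split} show that either function $f$ satisfies
\[
 \|m_n(D)f\|_{L^2(\R;H^1(B'))}\leq Cne^{n/2},\qquad n\geq1.
\]
The case $n=1$, together with $f\in L^2$, takes care of the part of \eqref{Decay} where $\varepsilon\sqrt{\tau_+}<1$. On the set where $n\leq\varepsilon\sqrt{\tau_+}<n+1$ we have $m_n\geq e^n/(5n^2)$. The integral of $\|\widehat f(\tau)\|^2_{H^1(B')}$ over this set is thus at most $Cn^6e^{-n}$. Summing over $n$, we get \eqref{Decay} with $\delta=\varepsilon/4$.
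\end{proof}

\section{Bessel means of a solution}\label{BesselSec}

The operators $\cosh(y\sqrt D)$ do not commute with time-dependent coefficients. We replace them by a sequence of averages whose commutators can be computed within the sequence.

\subsection{The symbols}
For a parameter $\lambda\in(0,1]$ and integers $m\geq0$, let
\begin{equation}\label{PhiDef}
 \Phi_m(\tau):=\sum_{k\geq0}\frac{m!\,(\lambda\tau)^k}{k!\,(m+k)!}=\gamma_m\int_{-1}^1\cosh\big(2\xi\sqrt{\lambda\tau}\big)(1-\xi^2)^{m-1/2}\,d\xi.
\end{equation}
Here $\gamma_m(1-\xi^2)^{m-1/2}d\xi$ is a probability measure, and the second equality is Poisson's integral for the Bessel functions. Comparing Taylor coefficients, we see that
\begin{equation}\label{Recur}
 \Phi_m'=\frac{\lambda}{m+1}\Phi_{m+1},\qquad\tau\Phi_m=\frac{m(m-1)}\lambda(\Phi_{m-2}-\Phi_{m-1}),
\end{equation}
the latter for $m\geq2$. Also $\Phi_m\to1$ pointwise as $m\to\infty$. For real $\tau$, \eqref{PhiDef} and \eqref{Recur} give
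\begin{equation}\label{PhiBound}
 |\Phi_m(\tau)|\leq e^{2\sqrt{\lambda\tau_+}},\qquad|\tau\Phi_m(\tau)|\leq\frac{2m^2}\lambda e^{2\sqrt{\lambda\tau_+}},
\end{equation}
again with $m\geq2$ in the second formula. In accordance with \eqref{Recur}, we define two operations on sequences $v=(v_m)$:
\begin{equation}\label{TLambda}
 (Tv)_m=\frac\lambda{m+1}v_{m+1},\qquad(\Lambda v)_m=\frac{m(m-1)}\lambda(v_{m-2}-v_{m-1}).
\end{equation}

\subsection{The equations satisfied by the means}
We keep the notation of Section \ref{DecaySec}. Let $L_j(t)$ be the operator of the form \eqref{Eq} with coefficients $D^ja/j!$, $D^jb/j!$ and $D^jc/j!$, evaluated at time $t$. On $\R\times B'$ we set
\[
 v_m:=\Phi_m(D)(\chi u).
\]

\begin{prop}\label{MeansProp}
Let $\lambda$ be sufficiently small. Then $v_m\to\chi u$ in $L^2(\R\times B')$. For almost every $t\in I'$, the sequence $v(t)=(v_m(t,\cdot))_{m\geq2}$ has the following properties.
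\begin{enumerate}[(i)]
\item We have $\|v_m(t)\|_{H^1(B')}=O(m^3)$.
\item For $m\geq4$ we have $\sum_{j\geq0}L_j(t)(T^jv(t))_m=(\Lambda v(t))_m$ in $H^{-1}(B')$.
\item Each $v_m(t)$ vanishes almost everywhere on $\{x\in B':u(t,x)=0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
We require $2\sqrt\lambda\leq\delta$ and $4\sqrt\lambda<\kappa$. The convergence of $v_m$ follows from \eqref{Decay}, \eqref{PhiBound} and dominated convergence. The same two estimates give
\begin{equation}\label{vmBound}
 \|v_m\|_{L^2(\R;H^1(B'))}\leq Cm^2,\qquad m\geq2.
\end{equation}
So $\sum_m m^{-6}\|v_m(t)\|_{H^1(B')}^2$ is integrable in $t$, which proves (i).

By \eqref{Decay} and Fubini's theorem, $\chi u(\cdot,x)$ and $\chi'u(\cdot,x)$ belong to $\cR_\delta$ for almost every $x\in B'$. By \eqref{PhiDef}, $\Phi_m(D)$ is an average of operators $\cosh(y\sqrt D)$ with $|y|\leq\delta$. Theorem \ref{ThmB} therefore shows that $v_m=0$ almost everywhere on $\{\chi u=0\}$. Another application of Fubini's theorem gives (iii). In the same way, $\Phi_m(D)(\chi'u)=0$ on $I'\times B'$. Since $(D-L)(\chi u)=-i\chi'u$, we deduce from \eqref{Recur} that
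\begin{equation}\label{PreSystem}
 (\Lambda v)_m=\Phi_m(D)L(\chi u)\quad\text{in }I'\times B'.
\end{equation}

It remains to expand the right-hand side. Let $g$ be an entry of $a-\Id$, $b$ or $c$, and let $f$ be $\chi u$ or one of its first derivatives in $x$. We claim that the Leibniz formula
\begin{equation}\label{Leibniz}
 \Phi_m(D)(gf)=\sum_{j\geq0}\frac{D^jg}{j!}\,\Phi_m^{(j)}(D)f
\end{equation}
holds with absolute convergence in $L^2(\R\times B')$. The Fourier transform of the left-hand side is
\[
 \frac1{2\pi}\int_\R\widehat g(\sigma)\sum_{j\geq0}\frac{\sigma^j}{j!}\Phi_m^{(j)}(\tau-\sigma)\widehat f(\tau-\sigma)\,d\sigma.
\]
We have $\Phi_m^{(j)}=\lambda^j\frac{m!}{(m+j)!}\Phi_{m+j}$. By \eqref{vmBound} and $(1+j)^2\leq4^j$, it follows that $\|\Phi_m^{(j)}(D)f\|\leq C_m(4\lambda)^j/j!$. If we put absolute values inside the sum and the integral, the resulting function has $L^2$-norm at most
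\[
 C_m\int_\R\|\widehat g(\sigma)\|_{L^\infty}\sum_{j\geq0}\frac{(4\lambda|\sigma|)^j}{(j!)^2}\,d\sigma\leq C_m'\int_\R e^{(4\sqrt\lambda-\kappa)\sqrt{|\sigma|}}\,d\sigma<\infty.
\]
So we may integrate term by term, and \eqref{Leibniz} follows. The formula is trivial for constant $g$. Finally, $\Phi_m^{(j)}(D)(\chi u)=(T^jv)_m$. Hence the right-hand side of \eqref{PreSystem} equals $\sum_jL_j(T^jv)_m$, with absolute convergence in $L^2(\R;H^{-1}(B'))$. This gives (ii).
\end{proof}

\section{Unique continuation for an infinite elliptic system}\label{SystemSec}

Time plays no part in this section. We consider operators $L_j=\dv(a_j\nabla)+b_j\cdot\nabla+c_j$ on a ball $B_{r_0}$, with $r_0\leq1$. We assume that $a_0$ is real and symmetric, that $a_0\geq M^{-1}\Id$, and that
\begin{equation}\label{LjBound}
 \|a_j\|_{W^{1,\infty}}+\|b_j\|_{L^\infty}+\|c_j\|_{L^\infty}\leq MR^jj!,\qquad j\geq0.
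\end{equation}

\begin{prop}\label{SystemProp}
There exists $\lambda_0=\lambda_0(d,M,R,r_0)>0$, and for each $\lambda\in(0,\lambda_0]$ there exists $r_1=r_1(d,M,r_0,\lambda)>0$, with the following property. Let $v=(v_m)_{m\geq2}$ be a sequence in $H^1(B_{r_0})$ whose norms grow at most polynomially, and which satisfies
\begin{equation}\label{System}
 \sum_{j\geq0}L_j(T^jv)_m=(\Lambda v)_m,\qquad m\geq4.
\end{equation}
If all $v_m$ vanish almost everywhere on a set $S$ which has $0$ as a density point, then
\[
 \lim_{K\to\infty}\|v_{4K}\|_{B_{r_1}}=0.
\]
\end{prop}

It is essential that $r_1$ depends neither on $v$ nor on $S$. In the proof we may assume that $a_0(0)=\Id$. Indeed, this is achieved by a linear change of variables which preserves the form of \eqref{System}, and which changes $M$ and the radii by amounts depending only on $d$ and $M$.

\subsection{A Carleman estimate}\label{CarlSec}
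Write $X=(x,y)\in\R^d\times\R$, and let
\[
 P=\dv_x(a_0\nabla_x)+\partial_y^2.
\]
For functions of $X$, the symbols $\nabla$ and $\Delta$ refer to all $d+1$ variables. We quote the following estimate of Escauriaza and Vessella \cite{EV}, in the form given by Naki\'c, Rose and Tautenhahn \cite[Theorem 2.1]{NRT}. We have rescaled their weight, and their parameter $\alpha$ is our $\alpha+1$.

\begin{thm*}[\textbf{Escauriaza--Vessella, Naki\'c--Rose--Tautenhahn}]
There exist positive constants $\mu,\alpha_0,C$, depending only on $d,M,r_0$, such that the weight
\[
 w(X)=\varphi(|X|),\qquad\varphi(r)=r\exp\Big(-\int_0^r\frac{1-e^{-\mu s}}s\,ds\Big)
\]
satisfies
\begin{equation}\label{EVest}
 \alpha^{3/2}\|w^{-\alpha-3/2}g\|+\alpha^{1/2}\|w^{-\alpha-1/2}\nabla g\|\leq C\|w^{-\alpha}Pg\|
\end{equation}
for all $\alpha\geq\alpha_0$ and all complex-valued $g\in H^2(\R^{d+1})$ with compact support in $\bB_{r_0}\setminus\{0\}$.
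\end{thm*}

We note that
\begin{equation}\label{WeightProp}
 re^{-\mu r}\leq\varphi(r)\leq r,\qquad(\log\varphi)'(r)=e^{-\mu r}/r.
\end{equation}
The operators $L_j$ are all of second order, so we also need to control $\nabla^2g$, with no loss in the power of $w$. Near the origin we use for this purpose a known estimate for the Laplacian (compare Regbaoui \cite{Regbaoui}), whose short proof we include.

\begin{lem}\label{CarlLem}
There exists $C_0=C_0(d,M,r_0)$ such that
\[
 \alpha^{1/2}\big(\|w^{-\alpha}g\|+\|w^{-\alpha}\nabla g\|\big)+\alpha^{-1}\|w^{-\alpha}\nabla^2g\|\leq C_0\|w^{-\alpha}Pg\|
\]
for all sufficiently large $\alpha\in\Z+d/2$ and all $g\in H^2(\R^{d+1})$ with compact support in $\bB_{r_0/2}\setminus\{0\}$.
\end{lem}

\begin{proof}
Since $w\leq1$, only the term with $\nabla^2g$ is not covered by \eqref{EVest}. We first show that
\begin{equation}\label{FlatCarl}
 \big\||X|^{-\alpha}\nabla^2g\big\|\leq C\alpha\big\||X|^{-\alpha}\Delta g\big\|.
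\end{equation}
Write $X=e^s\omega$ with $|\omega|=1$, and $g=e^{\beta s}G(s,\omega)$, where $\beta=\alpha+2-(d+1)/2\in\Z+1/2$. The left-hand side of \eqref{FlatCarl} is at most $C(\beta^2\|G\|+\beta\|G\|_{H^1}+\|G\|_{H^2})$, with norms taken on the product of $\R$ and the sphere. The norm on the right-hand side equals that of
\[
 \big((\partial_s+\beta)^2+(d-1)(\partial_s+\beta)+\Delta_\omega\big)G.
\]
On the product of $e^{i\xi s}$ and a spherical harmonic of degree $\ell$, this operator acts as multiplication by $(i\xi+\beta-\ell)(i\xi+\beta+\ell+d-1)$. Since $|\beta-\ell|\geq1/2$, the modulus of this number is at least $C^{-1}(\beta+|\xi|+\ell)^2/\beta$. This proves \eqref{FlatCarl}.

For $0<\gamma\leq1$, let $\eta$ be a cutoff which equals $1$ on $\bB_{\gamma/\alpha}$, is supported in $\bB_{2\gamma/\alpha}$, and satisfies $|\nabla^j\eta|\leq C(\alpha/\gamma)^j$ for $j\leq2$. Put $g_1=\eta g$ and $g_2=g-g_1$. On the support of $g_1$, the weights $w^{-\alpha}$ and $|X|^{-\alpha}$ differ by a factor of at most $e^{2\mu}$, and
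\[
 |(P-\Delta)g_1|\leq C\gamma\alpha^{-1}|\nabla^2g_1|+C|\nabla g_1|.
\]
We fix $\gamma$ so small that the second derivatives can be absorbed in \eqref{FlatCarl}. Then
\begin{equation}\label{Inner}
 \alpha^{-1}\|w^{-\alpha}\nabla^2g_1\|\leq C\big(\|w^{-\alpha}Pg_1\|+\|w^{-\alpha}\nabla g_1\|\big).
\end{equation}
Next, apply the interior $H^2$-estimate for $P$ to $w^{-\alpha}g_2$. We have $|\nabla^jw^{-\alpha}|\leq C\alpha^jw^{-\alpha-j}$ for $j\leq2$, and $w^{-1}\leq C\alpha$ on the support of $g_2$. This gives
\begin{equation}\label{Outer}
 \alpha^{-1}\|w^{-\alpha}\nabla^2g_2\|\leq C\big(\|w^{-\alpha}Pg_2\|+\alpha^{1/2}\|w^{-\alpha-1/2}\nabla g_2\|+\alpha^{3/2}\|w^{-\alpha-3/2}g_2\|\big).
\end{equation}
On the support of $\nabla\eta$ the weight $w$ is comparable to $1/\alpha$. Hence $|\nabla\eta|\leq Cw^{-1}$ and
\[
 |[P,\eta]g|\leq C\alpha^{1/2}\big(w^{-1/2}|\nabla g|+w^{-3/2}|g|\big).
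\]
By \eqref{EVest}, the right-hand sides of \eqref{Inner} and \eqref{Outer} are therefore at most $C\|w^{-\alpha}Pg\|$.
\end{proof}

By summing over coordinates, we see that the lemma also holds for functions with values in a separable Hilbert space, after an absolute increase of $C_0$.

\subsection{The order of vanishing}
Let $v$ and $S$ be as in Proposition \ref{SystemProp}. For $n\geq2$ and $1<\nu\leq2$, let $\cH_{n,\nu}$ be the Hilbert space of scalar sequences $(z_m)_{m\geq n}$ with squared norm $\sum_{m\geq n}\nu^{-2m}|z_m|^2$. We regard $v$ as a function with values in $\cH_{n,\nu}$ by discarding its entries with $m<n$. From \eqref{TLambda} we get the following bound for operator norms on $\cH_{n,\nu}$:
\begin{equation}\label{TBound}
 \|T^j\|\leq(2\lambda)^j\frac{n!}{(n+j)!}\leq\frac{(2\lambda)^j}{n\,j!},\qquad j\geq1.
\end{equation}
By \eqref{LjBound} and \eqref{TBound}, if $\lambda_0$ is small, then $\sum_jL_jT^j$ is a divergence form operator with bounded operator-valued coefficients. Its leading coefficient is Lipschitz, and it differs from $a_0$ by at most $(2M)^{-1}$ in norm, so it is coercive. Caccioppoli's inequality and the difference quotient proof of $H^2$-regularity apply without change to such systems. For $n\geq4$ and $2r\leq r_0$, they yield
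\begin{equation}\label{Cacc}
 r\|\nabla v\|_{B_r}+r^2\|\nabla^2v\|_{B_r}\leq C\big(\|v\|_{B_{2r}}+r^2\|\Lambda v\|_{B_{2r}}\big),
\end{equation}
where all functions take values in $\cH_{n,\nu}$. The right-hand side is finite because the norms of the $v_m$ grow polynomially.

\begin{lem}\label{OrderLem}
For every even $n\geq4$ and every $\nu\in(1,2]$, we have
\[
 \|v\|_{H^2(B_r;\cH_{n,\nu})}=O(r^{n-4}),\qquad r\to0^+.
\]
\end{lem}

\begin{proof}
Put $N_{n,\nu}(r)=\|v\|_{L^2(B_r;\cH_{n,\nu})}$. We show by induction over even $n\geq2$ that $N_{n,\nu}(r)=O(r^{n-2})$ for all $\nu\in(1,2]$. The case $n=2$ is clear.

Let $n\geq4$. The factor $m(m-1)$ in \eqref{TLambda} is absorbed if we replace $\nu$ by some $\nu'\in(1,\nu)$. The induction hypothesis thus gives
\begin{equation}\label{LambdaOrder}
 \|\Lambda v\|_{L^2(B_r;\cH_{n,\nu})}\leq CN_{n-2,\nu'}(r)=O(r^{n-4}).
\end{equation}
Choose $p>2$ such that $H^1(B_1)\subset L^p(B_1)$. Since $v_m=0$ on $S$, the inequalities of H\"older and Sobolev give
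\[
 \|v_m\|_{B_r}\leq\epsilon(r)\big(\|v_m\|_{B_r}+r\|\nabla v_m\|_{B_r}\big),\qquad\epsilon(r)=C\Big(\frac{|B_r\setminus S|}{|B_r|}\Big)^{1/2-1/p}.
\]
We sum over $m$ and use \eqref{Cacc} and \eqref{LambdaOrder} to obtain
\[
 N_{n,\nu}(r)\leq C\epsilon(r)\big(N_{n,\nu}(2r)+r^{n-2}\big).
\]
Now $\epsilon(r)\to0$, since $0$ is a density point of $S$. So the function $q(r)=r^{2-n}N_{n,\nu}(r)$ satisfies $q(r)\leq q(2r)/2+1$ for small $r$, and it is bounded. This completes the induction. The lemma follows from \eqref{Cacc} and \eqref{LambdaOrder}.
\end{proof}

\subsection{Adding a variable}
From now on $K\geq2$ is an integer and $\cH=\cH_{4K,2}$. We write $C_*$ for constants which may depend on $v$ and $\lambda$, but not on $K$. Define the $\cH$-valued function
\[
 W(x,y):=\sum_{k=0}^K(-1)^k\frac{y^{2k}}{(2k)!}\Lambda^kv(x).
\]
The entry $(\Lambda^kv)_m$ involves only those $v_i$ with $m-2k\leq i\leq m$. So $W$ involves only those $v_i$ with $i\geq2K$. By Lemma \ref{OrderLem}, applied with $n=2K$ and $\nu=3/2$, we have for each fixed $K$ that
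\begin{equation}\label{WOrder}
 \|W\|_{H^2(\bB_r;\cH)}=O(r^{2K-4}),\qquad r\to0^+.
\end{equation}

We also need a bound which is uniform in $K$. By \eqref{Cacc} with $\nu=e^{1/4}$, we have $\|v_m\|_{H^2(B_{r_0/2})}\leq C_*e^{m/4}$ for $m\geq4$. Hence $(\Lambda^kv)_m$ has norm at most $C_*(2m^2/\lambda)^ke^{m/4}$ when $k\leq K$ and $m\geq4K$. Put $y_0=\sqrt\lambda/12$. For complex $y$ with $|y|\leq2y_0$, the $m$-th entry of $W(\cdot,y)$ then has norm at most
\[
 C_*\exp\big(m|y|\sqrt{2/\lambda}+m/4\big)\leq C_*e^{m/2}.
\]
Since $e^{1/2}<2$, we conclude that
\begin{equation}\label{WBound}
 \|W(\cdot,y)\|_{H^2(B_{r_0/2};\cH)}\leq C_*,\qquad y\in\mathbb C,\ |y|\leq2y_0.
\end{equation}

The function $W$ nearly solves an elliptic equation with memory in $y$. To state this, let
\[
 Yg(y)=\frac y2\int_0^yg(y')\,dy'.
\]
The operator $Y$ commutes with $T$ and with $\nabla_x$, and by induction
\begin{equation}\label{YPower}
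 Y^lg(y)=\frac{y}{2\,(l-1)!}\int_0^y\Big(\frac{y^2-y'^2}4\Big)^{l-1}g(y')\,dy',\qquad l\geq1.
\end{equation}

\begin{lem}\label{LiftLem}
Assume that $16\lambda R\leq1$, and let
\[
 Q:=\partial_y^2W+\sum_{j\geq0}L_j(T-Y)^jW.
\]
Then $\|Q(\cdot,y)\|_{L^2(B_{r_0/2};\cH)}\leq C_*(|y|/y_0)^{2K}$ for $|y|\leq y_0$.
\end{lem}

\begin{proof}
Consider analytic functions on the disk $|y|\leq2y_0$ with values in $H^2(B_{r_0/2};\cH)$, under the supremum norm. By \eqref{YPower}, on this space $\|Y^l\|\leq(2y_0^2)^l/l!\leq(2\lambda)^l/l!$. By \eqref{TBound} the same bound holds for $T^l$. Therefore
\begin{equation}\label{Binom}
 \|(T-Y)^j\|\leq\frac{(2\lambda)^j}{j!}\sum_{l=0}^j\binom jl^2\leq\frac{(8\lambda)^j}{j!}.
\end{equation}
By \eqref{LjBound} and \eqref{WBound}, the series defining $Q$ converges uniformly in $y$. Using Cauchy's estimate for $\partial_y^2W$, we see that $Q$ is an even analytic function with values in $L^2(B_{r_0/2};\cH)$, bounded by $C_*$ for $|y|\leq y_0$. By the Schwarz lemma, it suffices to show that the coefficient of $y^{2k}$ in $Q$ is zero for each $k<K$.

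From \eqref{TLambda} we compute
\[
 (\Lambda Tz)_m=mz_{m-1}-(m-1)z_m,\qquad(T\Lambda z)_m=mz_{m-1}-mz_m.
\]
Thus $\Lambda T-T\Lambda$ is the identity. By iteration,
\[
 \Lambda^kT^j=\sum_{l=0}^{\min(j,k)}\binom jl\frac{k!}{(k-l)!}\,T^{j-l}\Lambda^{k-l}
\]
in all entries with index $m\geq2k+2$. On the other hand, the monomials $e_k=(-1)^ky^{2k}/(2k)!$ satisfy
\[
 (-Y)^le_{k-l}=\frac{k!}{(k-l)!}\,e_k,\qquad\partial_y^2e_{k+1}=-e_k.
\]
For $k<K$, the coefficient of $e_k$ in $(T-Y)^jW$ is therefore $\Lambda^kT^jv$, and the coefficient of $e_k$ in $Q$ is
\[
 \Lambda^k\Big(\sum_{j\geq0}L_jT^jv-\Lambda v\Big).
\]
Its entries with index $m\geq4K$ vanish by \eqref{System}.
\end{proof}

Lemma \ref{CarlLem} loses a factor $\alpha$ on the second derivatives. The next lemma shows that the memory terms gain it back. Let
\[
 \rho=\min\big(y_0/2,\ r_0/8,\ \mu^{-1}\log2\big).
\]

\begin{lem}\label{MemoryLem}
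If $1\leq\alpha\leq4K$ and $j\geq1$, then all $\cH$-valued functions $g$ with $w^{-\alpha}g\in L^2(\bB_\rho;\cH)$ satisfy
\[
 \|w^{-\alpha}(T-Y)^jg\|_{\bB_\rho}\leq\frac{(8\lambda)^j}{\alpha\,j!}\|w^{-\alpha}g\|_{\bB_\rho}.
\]
\end{lem}

\begin{proof}
By \eqref{WeightProp}, the derivative of $\log\varphi(r)$ with respect to $r^2$ is at least $1/(4\rho^2)$ for $r\leq\rho$. Put $\beta=\alpha/(4\rho^2)$. For $(x,y)\in\bB_\rho$ and $0<y'<y$ we get
\[
 w(x,y')^\alpha w(x,y)^{-\alpha}\leq e^{-\beta(y^2-y'^2)}.
\]
For fixed $x$ and $y>0$, the operator $w^{-\alpha}Yw^\alpha$ thus has a kernel which is bounded by $\frac y2e^{-\beta(y^2-y'^2)}$ and supported in $0<y'<y$. The integral of this bound in $y$ is $1/(4\beta)$. Its integral in $y'$ is at most $1/(2\beta)$, because $y^2-y'^2\geq y(y-y')$. The case $y<0$ is symmetric. By Schur's test, $Y$ has norm at most $2\rho^2/\alpha$ on the weighted space.

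By \eqref{YPower}, the kernel of $Y^l$ is at most $(\rho^2/4)^{l-1}/(l-1)!$ times that of $Y$. Since $\rho^2\leq\lambda$, it follows that
\[
 \|Y^l\|\leq\frac{(2\rho^2)^l}{\alpha\,l!}\leq\frac{(2\lambda)^l}{\alpha\,l!},\qquad l\geq1.
\]
The same bound holds for $T^l$, by \eqref{TBound} with $n=4K\geq\alpha$. Now expand $(T-Y)^j$ as in \eqref{Binom}. Each term contains at least one factor $1/\alpha$.
\end{proof}

\subsection{Proof of Proposition \ref{SystemProp}}
Let $\alpha=K+d/2$, with $K$ so large that Lemma \ref{CarlLem} applies and $\alpha+2<2K-4$. By \eqref{WOrder}, the quantity
\[
 \cN:=\alpha^{1/2}\big(\|w^{-\alpha}W\|_{\bB_\rho}+\|w^{-\alpha}\nabla W\|_{\bB_\rho}\big)+\alpha^{-1}\|w^{-\alpha}\nabla^2W\|_{\bB_\rho}
\]
is finite. Fix $\zeta\in C_c^\infty(\bB_{2\rho})$ equal to $1$ on $\bB_\rho$. We may apply Lemma \ref{CarlLem} to $\zeta W$. Indeed, by \eqref{WOrder}, cutting this function off at distance $r$ from the origin produces an error $O(r^{2K-6-\alpha})$, which tends to zero with $r$.

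By \eqref{WeightProp} we have $w\geq\rho/2$ outside $\bB_\rho$. By \eqref{WBound} and Cauchy's estimates, $\|W\|_{H^2(\bB_{2\rho};\cH)}\leq C_*$. Hence
\begin{equation}\label{Almost}
 \cN\leq C_0\|w^{-\alpha}PW\|_{\bB_\rho}+C_*(2/\rho)^\alpha.
\end{equation}
By the definition of $Q$,
\[
 PW=Q-b_0\cdot\nabla_xW-c_0W-\sum_{j\geq1}L_j(T-Y)^jW.
\]
On $\bB_\rho$ we have $w\geq|y|/2$. Since $\alpha\leq2K$ and $\rho\leq y_0$, Lemma \ref{LiftLem} gives $\|w^{-\alpha}Q\|_{\bB_\rho}\leq C_*(2/\rho)^\alpha$. The terms with $b_0$ and $c_0$ contribute at most $M\alpha^{-1/2}\cN$. For the series, we apply Lemma \ref{MemoryLem} to $W$, $\nabla_xW$ and $\nabla_x^2W$. By \eqref{LjBound}, its contribution is at most
\[
 C_dM\sum_{j\geq1}(8\lambda R)^j\,\cN\leq16C_dMR\lambda\,\cN,
\]
where $C_d$ depends only on $d$.

Our last requirement on $\lambda_0$ is that $16C_0C_dMR\lambda_0\leq1/4$. For large $K$ the multiples of $\cN$ on the right of \eqref{Almost} can then be absorbed, and we get $\cN\leq C_*(2/\rho)^\alpha$. Let $r_1=\rho/64$. As $w\leq r_1$ on $\bB_{r_1}$,
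\[
 \|W\|_{H^1(\bB_{r_1};\cH)}\leq C_*32^{-K}.
\]
The first entry of $W(x,0)$ is $v_{4K}(x)$, and it carries the weight $2^{-4K}$ in the norm of $\cH$. The trace theorem gives $\|v_{4K}\|_{B_{r_1}}\leq C_*16^K32^{-K}$, which tends to zero. \qed

\section{Proofs of Theorems \ref{ThmA} and \ref{ThmC}}\label{FinalSec}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Only the implication (i) $\Rightarrow$ (ii) needs a proof. Fix $(t_*,x_*)\in\cO$, and let $I'\times B'$ and $\chi$ be as in Proposition \ref{DecayProp}. Choose a ball $B''$ around $x_*$ and $r_0\in(0,1]$ such that $x+B_{r_0}\subset B'$ for all $x\in B''$. The operators $L_j(t)$ satisfy \eqref{LjBound} with constants independent of $t$. Fix $\lambda$ so small that Propositions \ref{MeansProp} and \ref{SystemProp} both apply, and let $r_1$ be the corresponding radius.

Since $v_{4K}\to u$ in $L^2(I'\times B')$, a subsequence of $v_{4K}(t)$ converges to $u(t,\cdot)$ in $L^2(B')$ for almost every $t\in I'$. Fix such a $t$ for which the conclusions of Proposition \ref{MeansProp} also hold. Let $S=\{x\in B':u(t,x)=0\}$, and let $S^*$ be the set of density points of $S$ in $B''$. If $x\in S^*$, then Proposition \ref{SystemProp}, applied on $x+B_{r_0}$, shows that $u(t,\cdot)=0$ almost everywhere on $x+B_{r_1}$. Thus $B''\cap(x+B_{r_1})\subset S^*$. As $r_1$ does not depend on $x$, the set $S^*$ is both open and closed in $B''$. So it is empty or equal to $B''$. By Lebesgue's density theorem, $u(t,\cdot)$ is then either non-zero almost everywhere in $B''$, or zero almost everywhere in $B''$.

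Cover $\cO$ by countably many cylinders $I'\times B''$ of this kind, and let $t$ lie outside the union of their exceptional sets. The points near which $u(t,\cdot)=0$ almost everywhere form an open subset of $\cO_t$. So do the points near which $u(t,\cdot)\neq0$ almost everywhere. These two sets are disjoint, and we have shown that they cover $\cO_t$. Each component of $\cO_t$ therefore lies in one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Since $V$ is bounded, Duhamel's formula gives unique solutions in $C([0,t_1];L^2(\Omega))$, forward and backward from any time. By linearity we may take the initial state to be zero. Suppose that $u_1\in L^2(\Omega)$ is orthogonal to all the final states, and let $u$ solve
\[
 i\partial_tu=Hu+\overline Vu,\qquad u(t_1)=u_1.
\]
Then $\langle\psi(t_1),u_1\rangle=-i\int_Eg\overline u\,dt\,dx$ for every $g$, so $u=0$ almost everywhere on $E$.

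We check that $u$ is a local solution. For $\chi\in C_c^\infty(0,t_1)$, the equation gives
\[
 \chi u=(H+i)^{-1}\big(i\partial_t(\chi u)-i\chi'u+(i-\overline V)\chi u\big).
\]
The resolvent is applied here to an element of $H^{-1}(\R;L^2(\Omega))$. It maps $L^2(\Omega)$ onto the domain of $H$, which by the closed graph theorem embeds continuously in $H^1(B)$ for each ball $B$ with closure in $\Omega$. Thus $\chi u\in H^{-1}(\R;H^1(B))$, and $u$ is a local solution for the admissible operator $L-\overline V$.

By Fubini's theorem, the slices of $E$ have positive measure for a set of times of positive measure. Theorem \ref{ThmA} gives $u(t)=0$ for at least one $t$, and by uniqueness $u_1=0$.
\end{proof}

\end{document}
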